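# Fourier decay and algebraic rigidity of self-affine measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every self-affine measure not carried by a hyperplane is $L^2$-flattening. We characterize, in all dimensions, the affine iterated function systems that have a self-affine measure whose Fourier transform does not tend to zero. We prove power Fourier decay whenever the linear parts are strongly irreducible and not conformal, which settles a conjecture of Li and Sahlsten. Finally, we determine the Zariski closures of self-affine sets and prove a self-affine version of Mattila's rigidity theorem. In particular, an algebraic surface contains a non-trivial self-affine set if and only if it contains a moment curve. This solves a problem of Feng and Käenmäki. No separation condition is assumed.

## 1. Introduction

Let $f_i(x)=A_ix+b_i$, $i\in I=\{1,\dots,|I|\}$, be invertible affine contractions of $\mathbb R^n$. Their attractor $E=\bigcup f_i(E)$ is a *self-affine set*. We always assume that it is non-trivial, that is, not a point. Positive probabilities $p_i$ determine a *self-affine measure* $\mu=\sum p_if_i\mu$ with support $E$. We call the system, or $\mu$, *spanning* if $E$ lies in no affine hyperplane. Put
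$$\hat\mu(\xi)=\int e^{i\xi\cdot x}\,d\mu(x),\qquad B_i=A_i^{\mathsf T},\qquad \Gamma=\langle B_i:i\in I\rangle\le GL_n(\mathbb R).$$

Feng and Käenmäki [FK] asked when a self-affine set or measure can concentrate on a curve or an algebraic surface. Fourier decay is a quantitative question of the same kind, since $\hat\mu(\xi)$ measures bias towards a family of parallel hyperplanes. Their basic example, an arc of $(t,t^2,\dots,t^n)$, shows the common difficulty: a spanning self-affine set can be close to a hyperplane in every small ball. We treat both questions by one method.

### Flattening

A compactly supported probability measure $\nu$ is *flattening* if for every $\varepsilon>0$ there are $\delta,C>0$ such that, for all $R\ge1$, the set
$$\{|\xi|\le R:\ |\hat\nu(\xi)|\ge R^{-\delta}\}$$
is covered by $CR^\varepsilon$ unit balls.

Extending work of Kaufman [Ka], Tsujii [Ts] proved this for self-similar measures on the line. Khalil [Kh] proved it for measures that are locally non-concentrated near hyperplanes; see also [BKS]. That hypothesis can fail for self-affine measures. Algom and Khalil [AK] treated images of self-similar measures on the line under non-degenerate curves.

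Call a set *separated* if its distinct points are at distance greater than $1$.

**Theorem A.** *Every spanning self-affine measure is flattening. More precisely, there are $C,\gamma>0$ such that for all $q,R\ge1$ and every separated set $\Xi$ of diameter at most $R$,*
$$\sum_{\xi\in\Xi}|\hat\mu(\xi)|^{2q}\le C\,R^{\,Ce^{-\gamma q}}.$$

### The Rajchman problem

The measure $\mu$ is *Rajchman* if $\hat\mu(\xi)\to0$ as $|\xi|\to\infty$. The systems with a non-Rajchman measure have been characterized in these cases:

- Bernoulli convolutions (Erdős [Er], Salem [Sa]);
- orientation-preserving systems on the line (Li–Sahlsten [LS2], Brémont [Br]);
- self-similar systems in $\mathbb R^n$ (Rapaport [Ra]);
- systems with all $A_i$ equal (Feng–Yi [FY]).

Li and Sahlsten [LS1] proved the Rajchman property when $n\ge2$ and $\Gamma$ is proximal and strongly irreducible. We settle the general case.

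A *Pisot tuple* is a non-empty tuple of distinct algebraic integers $\theta_1,\dots,\theta_r$ of modulus greater than $1$ whose other Galois conjugates all have modulus less than $1$. Choose the origin so that $b_1=0$, and extend the dot product bilinearly to $\mathbb C^n$. The system is *virtually Pisot* if there are a Pisot tuple, non-zero vectors $v_1,\dots,v_r\in\mathbb C^n$, and a finite-index subgroup $\Gamma_0\le\Gamma$ such that:

- **(P1)** for each $h\in\Gamma_0$ there is $m\in\mathbb Z$ with $hv_j=\theta_j^mv_j$ for all $j$;
- **(P2)** for each $h\in\Gamma$ and $i\in I$ there is $Q\in\mathbb Q[X]$ with $hv_j\cdot b_i=Q(\theta_j)$ for all $j$.

**Theorem B.** *A spanning affine system has a non-Rajchman self-affine measure if and only if it is virtually Pisot.*

### Power decay

We say that $\nu$ has *power decay* if $|\hat\nu(\xi)|=O(|\xi|^{-\alpha})$ for some $\alpha>0$. Li and Sahlsten [LS1] proved this for $\mu$ when $n\ge2$ and the Zariski closure of $\Gamma$ is a connected, $\mathbb R$-split reductive group acting irreducibly. Their proof rests on the discretized sum-product theorem. They conjectured [LS1, §1.2] that power decay holds for all proximal strongly irreducible groups, and even without proximality.

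A *conformal subspace* is a non-zero subspace $W\subset\mathbb R^n$ which is preserved by a finite-index subgroup of $\Gamma$, and on which that subgroup acts by similarities of some inner product.

**Theorem C.** *If $\mu$ is spanning and $\Gamma$ has no conformal subspace, then $\mu$ has power decay. In particular, $\mu$ has power decay whenever $\Gamma$ is strongly irreducible and is not conjugate to a group of similarities.*

This proves the conjecture in the proximal case. It also removes proximality, except for systems that are self-similar in suitable coordinates. Some exception is necessary: the strongly irreducible planar system $z/(2+i)$, $z/(2+i)+1$ is virtually Pisot. We do not characterize power decay when a conformal subspace exists. That problem includes the case of Bernoulli convolutions.

### Varieties containing self-affine sets

Mattila [Ma] proved that a self-similar set with the open set condition either lies in an $m$-plane or meets every $m$-dimensional $C^1$ submanifold in a null set. Feng and Käenmäki [FK] classified the analytic curves containing a self-affine set, and showed that compact algebraic surfaces contain none. They called the characterization of all algebraic surfaces containing one "the ultimate open question". They also asked when a self-affine measure can charge an analytic curve.

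Choose affine coordinates and positive integers $a_1,\dots,a_n$, and put $\delta_t=\operatorname{diag}(t^{a_1},\dots,t^{a_n})$ for $t>0$. An affine vector field $X$ has *weight* $j$ if $\delta_tX\delta_t^{-1}=t^jX$. A *graded orbit* is a set $\exp(\mathfrak u)\cdot0$, where $\mathfrak u$ is a Lie algebra spanned by affine vector fields of positive weight.

Examples are graphs of quadratic forms, the Cayley surface $z=xy-x^3/3$, and the *moment curves*
$$\{x_0+sv_1+\dots+s^kv_k:s\in\mathbb R\},\qquad k\ge1,\quad v_1,\dots,v_k\text{ linearly independent}.$$
From now on, $V$ denotes the Zariski closure of $E$ in $\mathbb R^n$.

**Theorem D.** *The Zariski closures of non-trivial self-affine sets are exactly the graded orbits of positive dimension. Each is, in suitable affine coordinates, the graph of a polynomial map. A real algebraic set contains a non-trivial self-affine set if and only if it contains a moment curve.*

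Let $F$ be a $C^\infty$ map from a neighbourhood of $E$ to $\mathbb R^d$. Call $F$ *non-degenerate* if there are no $x\in E$ and $\xi\ne0$ for which $\xi\cdot(F-F(x))|_V$ vanishes to infinite order at $x$.

**Theorem E.** *Let $\mu$ be any self-affine measure and let $F$ be non-degenerate. Then $F\mu$ is flattening. If $\mu$ is spanning and $\Gamma$ is completely reducible with no conformal subspace, then $V=\mathbb R^n$ and $F\mu$ has power decay.*

**Corollary F.** *Let $\mu$ be any self-affine measure.*

1. *Suppose $\phi$ is $C^\infty$ near $x\in E$ and $\phi|_V$ does not vanish to infinite order at $x$. Then $\mu\{y\in\Omega:|\phi(y)|\le r\}=O(r^\alpha)$ for some neighbourhood $\Omega$ of $x$ and some $\alpha>0$.*
2. *If $Y$ is a $C^\infty$ submanifold with $\mu(Y)>0$, then $\dim V\le\dim Y$. If $Y$ is also analytic, it contains a non-empty open subset of $V$.*
3. *If $\mu$ charges a one-dimensional $C^\infty$ submanifold, then $E$ lies in a moment curve.*

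Section 6 shows that $C^\infty$ cannot be replaced here by any fixed $C^k$.

**Methods.** The main new tool is a repulsion principle for frequencies at which little cancellation occurs (Lemma 2.2). The count that follows it is a variant of the Erdős–Kahane argument. Deducing decay from flattening and non-concentration goes back to [Ka] and is developed in [BKS]. The polynomial lift in Section 6 extends [FK, Lemma 3.1] and its use in [AK].

**Notation.** For a word $w=w_1\dots w_k$, put $f_w=f_{w_1}\circ\dots\circ f_{w_k}$ and $p_w=\prod p_{w_j}$. Let $A_w$ be the linear part of $f_w$, and let $B_w=A_w^{\mathsf T}$. Set
$$\rho=\max\|A_i\|<1,\qquad D=\max\|A_i^{-1}\|>1.$$
Let $\omega$ be an infinite word with independent letters of law $(p_i)$. For $\xi\in\mathbb R^n$, the *walk* $\xi_k=B_{\omega|k}\xi$ satisfies $D^{-1}|\xi_k|\le|\xi_{k+1}|\le\rho|\xi_k|$. Its transition operator is $Th(\xi)=\sum p_ih(B_i\xi)$.

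## 2. Proof of Theorem A

Assume that $\mu$ is spanning. Give complex Lipschitz functions on $E$ the submultiplicative norm $\|g\|=\sup|g|+\operatorname{Lip}(g)$. Write $e_\xi(x)=e^{i\xi\cdot x}$, and define
$$M(\xi)=\sup_{\|g\|\le1}\Big|\int e_\xi g\,d\mu\Big|.$$
The supremum is attained, by the Arzelà–Ascoli theorem. The function $M$ is continuous and positive, and
$$|\hat\mu|\le M\le1,\qquad M(\xi+\zeta)\le(1+|\zeta|)M(\xi).\tag{2.1}$$
Self-affinity gives
$$\int e_\xi g\,d\mu=\sum_{|w|=k}p_w\,e^{i\xi\cdot f_w(0)}\int e_{B_w\xi}\,(g\circ f_w)\,d\mu.\tag{2.2}$$
Since $\|g\circ f_i\|\le\|g\|$, we have $M\le TM$, and hence $M^2\le T(M^2)$. Similarly $|\hat\mu|\le T|\hat\mu|$.

**Lemma 2.1.** *If $\zeta\ne0$, then $M(\zeta)<1$.*

*Proof.* Otherwise a maximizer $g$ has $\sup|g|=1$, so it is constant. Then $e_\zeta$ is constant on $E$. For a sufficiently long word $w$, the function $\zeta\cdot x$ is therefore constant on $f_w(E)$. This contradicts spanning. ∎

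Fix $\eta>0$ such that $M(\zeta)<1-13\eta$ for $1\le|\zeta|\le D$. Then fix $L\ge1$ with
$$(1+\operatorname{diam}E)(1+D)\rho^L\le\eta.$$
Call $\xi$ *resonant* if $M(\xi)^2\ge(1-\eta)\,T^L(M^2)(\xi)$.

**Lemma 2.2.** *The distance between two resonant frequencies never lies in $[1,D]$.*

*Proof.* Suppose $\xi$ and $\xi'=\xi+\zeta$ are resonant, with $1\le|\zeta|\le D$. By symmetry, assume $M(\xi')\ge M(\xi)$. Put $s=(T^L(M^2)(\xi))^{1/2}$. Then $M(\xi)$ and $M(\xi')$ are both at least $(1-\eta)s$.

Fix $x_0\in E$. For $w\in I^L$, put $x_w=f_w(x_0)$ and $a_w=\int e_\xi\circ f_w\,d\mu$. In the Hilbert space $\ell^2(I^L,p)$ we have $\|a\|_2\le s$. If $\|h\|\le1+D$, the choice of $L$ gives
$$\|h\circ f_w-h(x_w)\|\le\eta.\tag{2.3}$$
Thus, by (2.2),
$$\Big|\int e_\xi h\,d\mu-\sum_wp_wa_wh(x_w)\Big|\le\eta\,T^LM(\xi)\le\eta s.\tag{2.4}$$

Choose $g,g'$ of norm at most $1$ with $\int e_\xi g\,d\mu=M(\xi)$ and $\int e_{\xi'}g'\,d\mu=M(\xi')$. Apply (2.4) to $h_1=g$ and $h_2=e_\zeta g'$. The vectors $u_j=(h_j(x_w))_w$ and $\bar a/s$ lie in the unit ball, and
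$$\operatorname{Re}\langle u_j,\bar a/s\rangle\ge1-2\eta.$$
Hence $\|u_j\|_2^2\ge1-4\eta$ and $\|u_j-\bar a/s\|_2^2\le4\eta$. It follows that $\|u_1-u_2\|_2^2\le16\eta$ and $\operatorname{Re}\langle u_2,u_1\rangle\ge1-12\eta$.

Finally, apply (2.3) to $h_2\bar h_1=e_\zeta g'\bar g$. Since $\|g'\bar g\|\le1$, we obtain
$$M(\zeta)\ge\Big|\int e_\zeta g'\bar g\,d\mu\Big|\ge1-13\eta,$$
a contradiction. ∎

Let $N_m=N_m(\xi,\omega)$ be the number of $k\in\{0,\dots,m-1\}$ for which $\xi_k$ is not resonant. Define $H$ and $\gamma>0$ by
$$H=\frac1L\sum_{l=0}^{L-1}T^l(M^2),\qquad e^{-\gamma}=1-\eta/L.$$
Then $M^2\le H\le1$.

**Lemma 2.3.** *We have $H\le TH$, and $e^{-\gamma N_k}H(\xi_k)$ is a submartingale.*

*Proof.* The functions $T^l(M^2)$ increase with $l$, so
$$TH-H=\big(T^L(M^2)-M^2\big)/L\ge0.$$
At a non-resonant point, this is at least $(\eta/L)T^L(M^2)\ge(\eta/L)TH$. So $H\le e^{-\gamma}TH$ at such points. ∎

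Choose $K$ such that every set of diameter at most $D$ can be partitioned into $K$ sets of diameter at most $1$.

**Lemma 2.4.** *Fix $\omega$ and $0\le t\le1$. If $\Xi$ is separated and $\operatorname{diam}(B_{\omega|m}\Xi)\le1$, then, with $0^0=1$,*
$$\sum_{\xi\in\Xi}t^{N_m(\xi,\omega)}\le(1+Kt)^m.$$

*Proof.* If $m=0$, then $\Xi$ has at most one point. If $m\ge1$, the set $B_{\omega|m-1}\Xi$ has diameter at most $D$. By Lemma 2.2, its resonant points form a set of diameter at most $1$. Its other points split into $K$ such sets, and each of these carries an extra factor $t$. Apply the induction hypothesis to the corresponding subsets of $\Xi$. ∎

Now let $\Xi$ be separated with diameter at most $R$, and let $m\ge0$ be least with $\rho^mR\le1$. Lemma 2.3 and Jensen's inequality give
$$|\hat\mu(\xi)|^{2q}\le H(\xi)^q\le\mathbb E\,e^{-\gamma qN_m}.$$
By Lemma 2.4,
$$\sum_{\xi\in\Xi}|\hat\mu(\xi)|^{2q}\le(1+Ke^{-\gamma q})^m\le CR^{Ce^{-\gamma q}}.$$
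Given $\varepsilon$, choose $q$ with $Ce^{-\gamma q}\le\varepsilon/2$ and put $\delta=\varepsilon/(4q)$. A maximal separated subset of $\{|\xi|\le R:|\hat\mu(\xi)|\ge R^{-\delta}\}$ then has $O(R^\varepsilon)$ points. This proves Theorem A. ∎

## 3. Proof of Theorem C

The first lemma is due to Furstenberg [Fu]. We recall its proof.

**Lemma 3.1.** *If $\Gamma$ preserves a probability measure $m$ on projective space, then it has a conformal subspace.*

*Proof.* Consider the subspaces $W$ of least dimension with $m(\mathbb PW)>0$. Distinct ones meet in null sets, so the largest mass is attained, and by finitely many of them. The stabilizer $\Gamma_0$ of one such $W$ has finite index. It preserves $m|_{\mathbb PW}$, which charges no proper subspace.

If $\Gamma_0$ were unbounded in $PGL(W)$, some sequence $h_j|_W/\|h_j|_W\|$ would converge to a non-zero singular map. The image of that map would carry $m|_{\mathbb PW}$, which is impossible. So $\Gamma_0$ is relatively compact in $PGL(W)$, and averaging gives the inner product. ∎

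Let $g_w(x)=B_wx/|B_wx|$ on the unit sphere $S$, and put $P\sigma=\sum p_ig_i\sigma$. The next lemma is a finite-resolution form of the classical principle that non-amenability gives a spectral gap.

**Lemma 3.2.** *Suppose the $g_i$ have no common invariant probability measure. Then there are $\ell\ge1$, $\Lambda>1$, $\lambda\in(0,1)$ and $r_0>0$ such that*
$$(P^{\ell k}\delta_x)(Y)\le2\lambda^k$$
*for all $x\in S$, $k\ge0$ and Borel sets $Y$ of diameter at most $r_0\Lambda^{-k}$.*

*Proof.* We first choose $\ell$ so that
$$\text{no probability measure }m\text{ satisfies }g_um=g_vm\text{ for all }u,v\in I^\ell.\tag{3.1}$$
Suppose such an $m$ existed for every $\ell$. By cancellation, $g_um$ would depend only on $|u|$ for $|u|\le\ell$. Each $g_i$ would then move $\ell^{-1}\sum_{j<\ell}g_1^jm$ by at most $2/\ell$ in total variation. A weak limit as $\ell\to\infty$ would be invariant. So (3.1) holds for some $\ell$.

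Put $k_r(x,y)=e^{-|x-y|^2/r^2}$. Let $h_r(z)=c_re^{-2|z|^2/r^2}$ have norm $1$ in $L^2(\mathbb R^n)$. Then
$$h_r(z-x)h_r(z-y)=k_r(x,y)\,h_r\Big(z-\frac{x+y}2\Big)^2.\tag{3.2}$$
For a finite positive measure $\sigma$ on $S$, define
$$\|\sigma\|_r^2=\|h_r*\sigma\|_2^2=\iint k_r\,d\sigma\,d\sigma.$$
Let $\Lambda>1$ be a Lipschitz constant for all $g_u^{-1}$, $u\in I^\ell$. Then
$$k_{r/\Lambda}(g_ux,g_uy)\le k_r(x,y).\tag{3.3}$$
We claim that there are $\lambda<1$ and $r_0>0$ with
$$\|P^\ell\sigma\|_{r/\Lambda}\le\lambda\|\sigma\|_r\qquad\text{for all }\sigma\text{ and all }r\le r_0.\tag{3.4}$$

By (3.3), this inequality holds with $\lambda=1$. So if the claim fails, there are $r_j\to0$ and $\sigma_j$ with $\|\sigma_j\|_{r_j}=1$ and $\|P^\ell\sigma_j\|_{r_j/\Lambda}\to1$. The functions $\phi_{j,u}=h_{r_j/\Lambda}*(g_u\sigma_j)$ lie in the unit ball of $L^2$, and the norm of $\sum_up_u\phi_{j,u}$ tends to $1$. By uniform convexity,
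$$\|\phi_{j,u}\|_2\to1,\qquad\|\phi_{j,u}^2-\phi_{j,v}^2\|_1\le2\|\phi_{j,u}-\phi_{j,v}\|_2\to0.\tag{3.5}$$

Consider the probability measures $\pi_j=k_{r_j}\cdot(\sigma_j\otimes\sigma_j)$. Partitioning $S$ into $O(r_j^{-n})$ sets of diameter at most $r_j$ and using Cauchy–Schwarz gives $\sigma_j(S)^2=O(r_j^{-n})$. Hence $\pi_j\{|x-y|>t\}\to0$ for each $t>0$. Along a subsequence, $\pi_j$ converges to a probability measure on the diagonal, which we identify with a measure $m$ on $S$.

The measure $k_{r_j/\Lambda}(g_ux,g_uy)\,d\sigma_j(x)\,d\sigma_j(y)$ is dominated by $\pi_j$, and its mass $\|\phi_{j,u}\|_2^2$ tends to $1$. So it has the same limit. By (3.2), $\phi_{j,u}^2\,dz\to g_um$ weakly. Now (3.5) gives $g_um=g_vm$ for all $u,v$, contrary to (3.1). This proves (3.4).

Iterating, $\|P^{\ell k}\delta_x\|_{r_0\Lambda^{-k}}\le\lambda^k$. The lemma follows, because $\sigma(Y)^2\le e\|\sigma\|_r^2$ when $\operatorname{diam}Y\le r$. ∎

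*Proof of Theorem C.* By Lemma 3.1, Lemma 3.2 applies. Let $|\xi|=R$ be large. Put $k=\lfloor a\log R\rfloor$, with $a>0$ fixed so small that $D^{\ell k}\le R^{1/2}$ and $\Lambda^k\le R^{1/4}$. Then $R^{1/2}\le|\xi_{\ell k}|\le R$.

The part of a unit ball in this annulus projects radially to a set of diameter at most $4R^{-1/2}\le r_0\Lambda^{-k}$. Hence $\xi_{\ell k}$ lies in any given unit ball with probability $O(R^{-\kappa})$, where $\kappa=a\log(1/\lambda)$. Theorem A with $\varepsilon=\kappa/2$ gives
$$|\hat\mu(\xi)|\le\mathbb E|\hat\mu(\xi_{\ell k})|\le R^{-\delta}+O(R^{-\kappa/2}).$$

For the last assertion, let $\Gamma$ be strongly irreducible. The affine hull of $E$ is invariant, so $\mu$ is spanning. A conformal subspace would have to be $\mathbb R^n$. Then $\Gamma$ would be relatively compact in $PGL_n(\mathbb R)$, and hence conjugate to a group of similarities. ∎

## 4. Proof of Theorem B

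In this section the system is spanning and $b_1=0$.

### Virtually Pisot systems have a non-Rajchman measure

This direction follows the idea of Erdős [Er]. Choose representatives $c$ of the cosets $\Gamma/\Gamma_0$, and polynomials with $cv_j\cdot b_i=Q_{c,i}(\theta_j)$. Choose $q\ge1$ with all $qQ_{c,i}\in\mathbb Z[X]$, and put
$$\zeta_N=2\pi q\sum_j\theta_j^Nv_j.$$
By Vandermonde's determinant, $\theta_1^Nv_1$ is a fixed linear combination of $\zeta_N,\dots,\zeta_{N+r-1}$. So the sequence $(\zeta_N)$ is unbounded.

By (P1), for each word $w$ we can write $B_wv_j=\theta_j^{-m(w)}c\,v_j$ for all $j$. Then
$$\zeta_N\cdot A_wb_i=2\pi\sum_j\theta_j^{N-m(w)}qQ_{c,i}(\theta_j).$$
This number is real, since a Pisot tuple is closed under complex conjugation. The vectors $A_wb_i$ span $\mathbb R^n$, so $\zeta_N\in\mathbb R^n$.

The same number lies within $C\lambda^{|N-m(w)|}$ of $2\pi\mathbb Z$, for fixed $C$ and $\lambda<1$. For $N<m(w)$ this is immediate. For $N\ge m(w)$, adding the terms for the remaining conjugates makes the sum an integer.

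Along any $\omega$, each integer occurs boundedly often among the $m(\omega|k)$. Indeed, $|\theta_1|^{-m(\omega|k)}$ is comparable to $|B_{\omega|k}v_1|$, which is multiplied by at most $\rho$ at each step.

The random point $\sum_{k\ge0}A_{\omega|k}b_{\omega_{k+1}}$ has law $\mu$. Its $k$th term vanishes when $\omega_{k+1}=1$, an event independent of $\omega|k$. Therefore
$$|1-\hat\mu(\zeta_N)|\le C(1-p_1)\,\mathbb E\sum_k\lambda^{|N-m(\omega|k)|}\le C'(1-p_1),$$
where $C'$ is independent of $N$ and of the weights. For $p_1$ close to $1$, the measure $\mu$ is not Rajchman.

### Systems with a non-Rajchman measure are virtually Pisot

We use the following theorem of Pisot and Környei [Pi, Ko], which is also used in [FY].

> Let $\Theta\subset\{|z|>1\}$ be finite, and let $P_\theta$, $\theta\in\Theta$, be non-zero complex polynomials. Suppose that $a_k=\sum_\theta P_\theta(k)\theta^k$ is real and $\sum_{k\ge0}\operatorname{dist}(a_k,\mathbb Z)^2<\infty$. Then each $\theta\in\Theta$ is an algebraic integer and $P_\theta\in\mathbb Q(\theta)[X]$. Moreover, if $\sigma:\mathbb Q(\theta)\to\mathbb C$ is an embedding with $|\sigma\theta|\ge1$, then $\sigma\theta\in\Theta$ and $P_{\sigma\theta}=\sigma P_\theta$.

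Let $\mathcal S$ be the semigroup of all $B_w$, including the identity. We use the following observation twice.

**(∗)** Let $h\le Th$ be bounded on an $\mathcal S$-invariant set, with upper limit $\beta$ at infinity. If $\xi^{(j)}\to\infty$ in this set and $h(\xi^{(j)})\to\beta$, then $h(B_w\xi^{(j)})\to\beta$ for every $w$.

This holds because $h\le T^{|w|}h$ and all weights are positive.

Assume now that $\mu$ is not Rajchman.

**Step 1: there are few nearly extremal frequencies.** Let $\beta_s$ be the maximum of $H$ on $\{D^{s-1}\le|\xi|\le D^s\}$. For $|\xi|\ge D^s$, let $\tau_s$ be the first time that $|\xi_k|\le D^s$. This stopping time is bounded, so Lemma 2.3 gives
$$H(\xi)\le\beta_s\,\mathbb E\,e^{-\gamma N_{\tau_s}}.\tag{4.1}$$
Thus $\beta_s$ decreases to $\beta=\limsup_{\xi\to\infty}H(\xi)>0$.

Fix $s_0$ such that $\beta'=\beta_{s_0}(1+e^{-\gamma})/2<\beta$. Put $\tau=\tau_{s_0}$ and
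$$Z=\{|\xi|\ge D^{s_0}:H(\xi)>\beta'\}.$$
By (4.1), $\mathbb P(N_\tau=0)\ge1/2$ for every $\xi\in Z$. Let $\Xi$ be a maximal separated subset of $Z$, and let $z(s)$ count its points of norm at most $D^s$.

For these points, $\tau=O(s)$. For fixed $\omega$ and $m$, only $O(1)$ points of $\Xi$ satisfy $\tau=m$ and $N_m=0$. To see this, partition $\{|\xi|\le D^{s_0}\}$ into sets of diameter at most $1$ and apply Lemma 2.4 with $t=0$. Summing over $m$ and taking expectations gives
$$z(s)\le C_0s.$$

**Step 2: an orbit of linear growth.** The sequence $z(s)-2C_0s$ tends to $-\infty$, so it has infinitely many record minima. At each of them,
$$z(s)-z(s-l)\le2C_0l\qquad(0\le l<s).$$
For these $s$, choose $\xi^{(s)}$ with $D^{s-2}\le|\xi^{(s)}|\le D^{s-1}$ and $H(\xi^{(s)})\ge\beta$. By (∗), each $B_w\xi^{(s)}$ lies in $Z$ for large $s$. Hence, for fixed $l$ and large $s$, the points $B_w\xi^{(s)}$ with $|w|\le l$ are covered by $2C_0(l+3)$ unit balls.

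Let $W_0$ be a subspace of least dimension from which some subsequence of $(\xi^{(s)})$ stays at bounded distance, and pass to that subsequence. Then $W_0\ne0$. If $B_u\ne B_w$ on $W_0$, then $|(B_u-B_w)\xi^{(s)}|\to\infty$. Otherwise a further subsequence would stay at bounded distance from $W_0\cap\ker(B_u-B_w)$. Therefore
$$\#\{B_w|_{W_0}:|w|\le l\}\le2C_0(l+3).\tag{4.2}$$
Also, (2.1) gives $H(\xi+\zeta)\le(1+|\zeta|)^2H(\xi)$. So $H$ does not tend to zero on $W_0$.

**Step 3: a virtually cyclic action.** Choose $g=B_1^\nu$, $\nu\ge1$, so that the algebra $\mathbb R[g]$ has least possible dimension. Then $\mathbb R[g^d]=\mathbb R[g]$ for every $d\ge1$. We claim that the $g$-invariant subspace $W$ generated by $W_0$ has two properties:

- **(a)** for each $h\in\mathcal S$ there are $d,d'\ge1$ with $hg^d=g^{d'}h$ on $W$;
- **(b)** the group $\Gamma_0$ of all $h\in\Gamma$ that agree on $W$ with a power of $g$ has finite index.

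Let $\mathcal O=\{h|_{W_0}:h\in\mathcal S\}\subset\operatorname{Hom}(W_0,\mathbb R^n)$. Each $\langle g\rangle$-orbit meeting $\mathcal O$ contributes at least $l/\nu-O(1)$ points to the set in (4.2). So there are finitely many such orbits. Choose representatives $x_1,\dots,x_t\in\mathcal O$, with $x_1$ the inclusion map. Let $U_a$ be the $g$-invariant subspace generated by the image of $x_a$. Thus $U_1=W$.

Fix $h\in\mathcal S$ and $a$. For each $k\ge0$, write
$$hg^kx_a=g^{k'}x_b,$$
where $k'$ and $b$ depend on $k$. Since $g$ is a contraction, $k'\to+\infty$ as $k\to\infty$. The Jordan form gives $\log\|g^kx_a\|=-\lambda_ak+n_a\log k+O(1)$ with $\lambda_a>0$. Comparing norms, we obtain constants $c_b,c_b'$ with
$$k'=c_bk+c_b'\log k+\epsilon(k),\qquad\epsilon\text{ bounded}.$$

Colour $k$ by $(b,\lfloor8\epsilon(k)\rfloor)$. By van der Waerden's theorem, every interval of a certain fixed length contains a monochromatic progression with $2n+1$ terms. If the interval is far enough out, the second differences of $k'$ along this progression have modulus less than $1$, so they vanish. Thus, for some $k,k',b,d'$ and $d\ge1$,
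$$hg^{k+jd}x_a=g^{k'+jd'}x_b\qquad(0\le j\le2n).$$
By Cayley–Hamilton, the difference of the two sides satisfies a linear recurrence of order $2n$ in $j$. The identity therefore holds for all $j\ge0$. Its left side tends to zero, so $d'\ge1$. Taking spans of images, we find that
$$hU_a=U_b,\qquad hg^d=g^{d'}h\ \text{ on }U_a.$$
This proves (a), and shows that $\mathcal S$ permutes the spaces $U_a$.

Suppose $h\in\mathcal S$ and $hW=W$. Taking determinants in (a) gives $d=d'$, so $h$ commutes with $g$ on $W$. Hence $h|_W$ is determined by $h|_{W_0}$, and these elements $h$ lie in at most $t$ cosets $h\Gamma_0$.

Every $h\in\mathcal S$ can be multiplied on the left, by an element of a fixed finite subset of $\mathcal S$, so that it preserves $W$. So $\mathcal S$ meets only finitely many cosets. This finite set of cosets is invariant under $\mathcal S$, and hence under $\Gamma$. This proves (b).

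**Step 4: a Diophantine condition.** Let $\mathcal W=\bigcup_{h\in\mathcal S}hW$. This is a finite union of subspaces, which $\mathcal S$ permutes transitively. By Step 2, $M$ does not tend to zero on $\mathcal W$. By (2.2), $M\le T^k|\hat\mu|+\rho^k\operatorname{diam}E$ for every $k$. So
$$\alpha=\limsup_{\mathcal W\ni\xi\to\infty}|\hat\mu(\xi)|>0.$$
By (∗), this upper limit is attained along a sequence in $W$.

Consider the returns of the finite Markov chain $B_{\omega|k}\Gamma_0$ to the coset $\Gamma_0$. At these times $B_{\omega|k}=g^m$ on $W$. The increments of $m$ are independent, identically distributed positive integers. They have finite mean, being bounded by a constant times the return time. They equal $1$ with positive probability, since $g\in\mathcal S$. By the renewal theorem there is $c_0>0$ such that
$$\mathbb P(\text{the walk from }\xi\text{ visits }g^m\xi)\ge c_0\qquad(\xi\in W,\ m\ge0).\tag{4.3}$$

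Put $\varepsilon=c_0\alpha/4$. Choose $R_0$ so that $|\hat\mu|\le\alpha+\varepsilon$ at all points of $\mathcal W$ of norm at least $R_0/D$. Let $\xi\in W$ satisfy $|\hat\mu(\xi)|\ge\alpha-\varepsilon$, and let $m\ge0$ satisfy $|g^m\xi|\ge R_0$. Stop the submartingale $|\hat\mu(\xi_k)|$ when first $|\xi_k|\le|g^m\xi|$. By (4.3),
$$\alpha-\varepsilon\le\alpha+\varepsilon-c_0\big(\alpha+\varepsilon-|\hat\mu(g^m\xi)|\big).$$
Therefore
$$|\hat\mu(g^m\xi)|\ge\alpha/2.\tag{4.4}$$

For a word $u$, define
$$\Delta_u(y)=\big|e^{iy\cdot f_u(0)}\hat\mu(B_uy)-\hat\mu(y)\big|.$$
By (2.2), $X_k=e^{i\xi\cdot f_{\omega|k}(0)}\hat\mu(\xi_k)$ is a martingale bounded by $1$. Orthogonality of its increments and (4.3) give
$$c_0p_u\sum_{m\ge0}\Delta_u(g^m\xi)^2\le\sum_{k\ge0}\mathbb E|X_{k+|u|}-X_k|^2\le|u|.$$
If $B_u=B_v$ on $W$ and $y\in W$, then
$$|\hat\mu(y)|\,\big|e^{iy\cdot(f_u(0)-f_v(0))}-1\big|\le\Delta_u(y)+\Delta_v(y).$$
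Together with (4.4), this yields
$$\sum_{m\ge0:\ |g^m\xi|\ge R_0}\big|e^{i\,g^m\xi\cdot(f_u(0)-f_v(0))}-1\big|^2\le C_{u,v},$$
with $C_{u,v}$ independent of $\xi$.

Let $\xi\to\infty$ through such frequencies. Along a subsequence, the last point $g^m\xi$ of norm at least $R_0$ converges to a non-zero vector $2\pi\zeta\in W$. Fatou's lemma gives
$$\sum_{k\ge0}\operatorname{dist}\big(g^{-k}\zeta\cdot(f_u(0)-f_v(0)),\mathbb Z\big)^2<\infty\qquad\text{whenever }B_u=B_v\text{ on }W.$$
Given a word $w$, apply (a) to $B_w$, and take $u=1^{\nu d}w$ and $v=w1^{\nu d'}$. Then $B_u=B_v$ on $W$, and $f_u(0)-f_v(0)=(A_1^{\nu d}-\mathrm{Id})f_w(0)$. So for every $w$ there is $d\ge1$ with
$$\sum_{k\ge0}\operatorname{dist}\big((g^{d-k}-g^{-k})\zeta\cdot f_w(0),\mathbb Z\big)^2<\infty.\tag{4.5}$$

**Step 5: the Pisot tuple.** Write $g^{-k}\zeta=\sum_\theta\theta^kZ_\theta(k)$, where $|\theta|>1$ and the $Z_\theta$ are non-zero polynomials with values in $W\otimes\mathbb C$. Let $s$ be their largest degree. Let $\theta_1,\dots,\theta_r$ be the numbers for which it is attained, and let $v_j$ be the leading coefficient of $Z_{\theta_j}$. Then $g^{-1}v_j=\theta_jv_j$, so (b) gives (P1).

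In the sequence in (4.5), the coefficient of $k^s\theta_j^k$ is
$$(\theta_j^{-d}-1)\,v_j\cdot f_w(0).$$
The coefficient of $k^s\theta^k$ is zero for every other $\theta$.

Suppose $v_j\cdot f_w(0)\ne0$. By the Pisot–Környei theorem, $\theta_j$ is an algebraic integer and $v_j\cdot f_w(0)\in\mathbb Q(\theta_j)$. Moreover, each conjugate $\sigma\theta_j$ of modulus at least $1$ equals some $\theta_{j'}$, and
$$v_{j'}\cdot f_w(0)=\sigma(v_j\cdot f_w(0)).$$
The points $f_w(0)$ span $\mathbb R^n$, so every $j$ admits such a word $w$. Thus $(\theta_j)$ is a Pisot tuple. By the Chinese remainder theorem, for each $w$ there is $Q_w\in\mathbb Q[X]$ with $v_j\cdot f_w(0)=Q_w(\theta_j)$ for all $j$.

Finally, each $h\in\Gamma$ has the form $B_wh_0$ with $h_0\in\Gamma_0$. Hence, for some $m\in\mathbb Z$,
$$hv_j\cdot b_i=\theta_j^m\,v_j\cdot A_wb_i=\theta_j^m\,(Q_{wi}-Q_w)(\theta_j).$$
A single rational polynomial takes the value $\theta_j^{-1}$ at every $\theta_j$, so (P2) follows. ∎

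## 5. Proof of Theorem D

We use two standard facts. Orbits of real algebraic groups are locally closed, and hence are embedded analytic submanifolds [Zi, §3.1]. A real algebraic group contains the hyperbolic part of the real Jordan decomposition of each of its elements [Mo, §4.3].

**Graded orbits are polynomial graphs.** The linear part of a field of positive weight strictly raises weights. So $U=\exp\mathfrak u$ is a unipotent algebraic group. It is normalized by $\delta_t$, and therefore $O=U\cdot0$ is a $\delta_t$-invariant embedded submanifold.

Choose a $\delta_t$-invariant complement to the tangent space $T_0O$. Near $0$, the set $O$ is the graph of an analytic map $h$ with $h(\delta_tx)=\delta_th(x)$ for $t\le1$. In eigencoordinates, the Taylor series of each component of $h$ has a single weighted degree. The weights are positive, so $h$ is a polynomial. The set $O$ and the whole graph of $h$ are $\delta_t$-invariant and agree near $0$, so they are equal.

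**The Zariski closure is a graded orbit.** We have $f_i(V)\subset V$. The descending chain of algebraic sets $f_i^k(V)$ stabilizes, so $f_i(V)=V$. Thus the real algebraic group $G$ of affine maps preserving $V$ contains all the $f_i$.

Put the origin at the fixed point of $f_1$. Choose coordinates in which the hyperbolic part of $A_1$ is $\operatorname{diag}(e^{-\lambda_1},\dots,e^{-\lambda_n})$. This matrix lies in $G$, and all $\lambda_j>0$.

The integer linear relations satisfied by $\lambda=(\lambda_j)$ define a rational subspace. So some vector $a$ of positive integers satisfies all of them. Suppose a polynomial $\sum c_\alpha y^\alpha$ in the diagonal entries vanishes at every power of our matrix. Then the $c_\alpha$ sum to zero over each level set of $\alpha\cdot\lambda$. Since $\alpha\cdot a$ is constant on these level sets, the polynomial also vanishes at $\delta_t=\operatorname{diag}(t^{a_j})$. Hence $\delta_t\in G$ for all $t>0$.

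The Lie algebra of $G$ is therefore a sum of weight spaces. Let $\mathfrak u$ be the sum of those of positive weight, and let $U=\exp\mathfrak u$. Fields of non-positive weight vanish at $0$. So $U\cdot0$ contains a neighbourhood of $0$ in the submanifold $G\cdot0$. Both orbits are $\delta_t$-invariant, and hence they coincide.

This orbit is an algebraic set, by the first part. It contains the points $f_w(0)$, which are dense in $E$. So $V\subset U\cdot0\subset V$.

**Every graded orbit occurs.** Let $O=U\cdot0$, and let $\Omega$ be a compact neighbourhood of the identity in $U$. Fix $t$ so small that $u\delta_t$ is a contraction for every $u\in\Omega$. Cover $\Omega$ by finitely many sets $u_i\delta_t\Omega\delta_t^{-1}$ with $u_i\in\Omega$, and put $f_i=u_i\delta_t$.

Then $\Omega\cdot0\subset\bigcup f_i(\Omega\cdot0)$ and $f_i(O)=O$. So the attractor satisfies $\Omega\cdot0\subset E\subset O$. A non-empty open subset of a polynomial graph is Zariski dense in it, so $V=O$.

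**Moment curves.** If $\dim V>0$, some $X(x)=Nx+b$ in $\mathfrak u$ has $b\ne0$. Since $N$ is nilpotent, the non-zero vectors $N^jb$ are linearly independent. Hence
$$\exp(sX)\cdot0=\sum_{j\ge1}\frac{s^j}{j!}N^{j-1}b$$
is a moment curve in $V$, and so in every algebraic set containing $E$.

Conversely, a moment curve is the graded orbit of $\partial_1+2x_1\partial_2+\dots+kx_{k-1}\partial_k$, with weights $a_j=j$. So it contains a non-trivial self-affine set. ∎

## 6. Smooth images and submanifolds

### The polynomial lift

For $k\ge1$, let $\mathcal P_k$ be the space of restrictions to $E$ of real polynomials of degree at most $k$, modulo constants. Give it a Euclidean norm. The map $P\mapsto P\circ f_i$ is an automorphism of $\mathcal P_k$, because $f_i(E)$ is Zariski dense in $V$. Comparing with the Lipschitz norm gives $\|P\circ f_w\|\le C_k\rho^{|w|}\|P\|$.

Fix $x_0\in E$, and define $\Phi:E\to\mathcal P_k^*$ by $\Phi(x)(P)=P(x)-P(x_0)$. Then
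$$\Phi(f_ix)(P)=\Phi(x)(P\circ f_i)+\Phi(f_ix_0)(P).$$
So $\Phi$ intertwines the $f_i$ with invertible affine maps, whose compositions of some fixed length are contractions. Hence $\mu_k=\Phi\mu$ is a self-affine measure. It is spanning by the definition of $\mathcal P_k$, and
$$|\hat\mu_k(P)|=\Big|\int e^{iP}\,d\mu\Big|.$$
By Theorem A, $\mu_k$ is flattening.

**Lemma 6.1.** *If $\mu$ is spanning and $\Gamma$ is completely reducible with no conformal subspace, then $V=\mathbb R^n$ and every $\mu_k$ has power decay.*

*Proof.* Let $\Pi$ be the group generated by the $f_i$, and let $\overline\Pi$ be its Zariski closure. The translations in $\overline\Pi$ form an invariant subspace $N$. By complete reducibility, the unipotent radical of $\overline\Pi$ has trivial linear part, so it lies in $N$.

It follows that $\overline\Pi$ acts completely reducibly on the affine functions on $\mathbb R^n/N$. An invariant complement to the constants consists of the functions vanishing at one point, and that point is fixed. So $E$ lies in a coset of $N$. Spanning gives $N=\mathbb R^n$. Since $\overline\Pi$ preserves $V$, also $V=\mathbb R^n$.

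The $f_w$ of a fixed positive length generate a normal subgroup of $\Pi$ with finite cyclic quotient. So if the system defining $\mu_k$ had a conformal subspace $W\subset\mathcal P_k$, a finite-index subgroup of $\Pi$ would act on $W$ by similarities. So would its Zariski closure, which has finite index in $\overline\Pi$ and therefore contains all translations.

Translations act unipotently on $\mathcal P_k$, and a unipotent similarity is the identity. Thus $P(x+b)-P(x)$ is constant in $x$, for every $P\in W$ and every $b$. So $W$ consists of linear forms, and it is a conformal subspace for $\Gamma$. This is a contradiction, and Theorem C applies to $\mu_k$. ∎

### Proof of Theorem E

After multiplying by a cutoff, assume that $F$ is smooth on $\mathbb R^n$. Use graph coordinates on $V$. By compactness there are $k_0$ and $c>0$ such that, for all $x\in E$ and $\xi\in\mathbb R^d$, some derivative of $\xi\cdot F|_V$ at $x$ of order between $1$ and $k_0$ has modulus at least $c|\xi|$.

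Fix $k\ge k_0$. Let $F_w$ be the Taylor polynomial of $F$ of degree $k$ at $f_w(x_0)$. Define a linear map $J_w:\mathbb R^d\to\mathcal P_k$ by $J_w\xi=\xi\cdot F_w\circ f_w$. We claim that
$$C_k^{-1}D^{-k_0|w|}|\xi|\le\|J_w\xi\|\le C_k|\xi|.\tag{6.1}$$

The upper bound is clear. For the lower bound, represent $J_w\xi$ by a polynomial $Q$ with coefficients $O_k(\|J_w\xi\|)$. Then $\xi\cdot F_w-Q\circ f_w^{-1}$ is constant on $V$. The derivatives of $Q\circ f_w^{-1}$ at $f_w(x_0)$ of orders $1,\dots,k_0$ are $O_k(D^{k_0|w|}\|J_w\xi\|)$. The choice of $k_0$ now gives (6.1). Note that the exponent in (6.1) does not depend on $k$.

Given $a>0$, put $m=\lceil a\log R\rceil$, and fix $k\ge k_0$ with $ka\log(1/\rho)\ge2$. Taylor's theorem gives, for $|\xi|\le R$,
$$|\widehat{F\mu}(\xi)|\le\sum_{|w|=m}p_w|\hat\mu_k(J_w\xi)|+O_k(R^{-1}).\tag{6.2}$$

Take $\delta<1$ from the flattening of $\mu_k$ with $\varepsilon=a$. Suppose $R$ is large and $|\widehat{F\mu}(\xi)|\ge R^{-\delta/2}$. Then $|\hat\mu_k(J_w\xi)|\ge R^{-\delta}$ for some $w\in I^m$. So $J_w\xi$ lies in one of $O(R^a)$ fixed unit balls. By (6.1), the set of these $\xi$ is covered by
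$$O\big(|I|^mD^{dk_0m}R^a\big)=O(R^{C'a})$$
unit balls, where $C'$ is independent of $a$. Since $a$ is arbitrary, $F\mu$ is flattening.

Under the additional hypotheses, take $R=|\xi|$ and choose $a$ with $ak_0\log D\le1/2$. Then $\|J_w\xi\|\ge c'R^{1/2}$ for all $w\in I^m$. Lemma 6.1 and (6.2) give power decay. ∎

### Proof of Corollary F

(1) We may assume $\phi(x)=0$. Then some derivative of $\phi|_V$ of positive order is non-zero near $x$. Choose $\Omega$ small and $m$ large. For every $w\in I^m$ such that $f_w(E)$ meets $\Omega$, the function $\phi\circ f_w$ is then non-degenerate. By Theorem E, $\nu=(\phi\circ f_w)\mu$ is flattening. Esseen's concentration inequality gives
$$\nu([-r,r])\le Cr\int_{|\xi|\le1/r}|\hat\nu(\xi)|\,d\xi=O(r^\delta+r^{1/2}).$$
Sum over these finitely many words.

(2) Locally, $Y$ is the zero set of a submersion $\psi$. Apply (1) to $\phi=|\psi|^2$ and use a countable cover. This shows that $\phi|_V$ vanishes to infinite order at $\mu$-almost every $x\in Y$. At such a point, $T_xV\subset T_xY$. If $\psi$ is analytic, then $\phi|_V$ vanishes identically near $x$.

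(3) By (2), $V$ is a one-dimensional polynomial graph. It contains a moment curve, so it equals that curve. ∎

### Finite smoothness does not suffice

Fix $k\ge2$ and $0<\tau<3^{-k}$. Let
$$f_1(x,y)=(x/3,\ \tau y),\qquad f_2(x,y)=((x+2)/3,\ \tau y+1-\tau).$$
Let $h_0$ be smooth on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Define an operator that sends $h$ to the function given on the three thirds of $[0,1]$ by
$$\tau h(3x),\qquad\tau+(1-2\tau)h_0(3x-1),\qquad1-\tau+\tau h(3x-2).$$
It is a contraction on the $C^k$ functions with the same endpoint $k$-jets as $h_0$. The maps $f_1,f_2$ send the graph of its fixed point into itself. So $E$ lies on a $C^k$ curve.

On the other hand, $E$ contains the points $(3^{-m},\tau^m)$. Since $\tau<1/9$, no line or parabola contains all of them. Theorem D gives $V=\mathbb R^2$, and by Corollary F every analytic curve is $\mu$-null. This answers in the negative the question in [FK, Remark 3.4(1)] of whether a self-affine set in a $C^2$ planar curve must lie in an analytic curve.
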